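\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[teo]{Example}
\newtheorem{rem}[teo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\bS}{\mathbb S}
\newcommand{\HC}{\mathcal H}
\newcommand{\NC}{\mathcal N}
\newcommand{\RC}{\mathcal R}
\newcommand{\bi}{{\boldsymbol i}}
\newcommand{\bj}{{\boldsymbol j}}
\newcommand{\tg}{\mathfrak t}
\newcommand{\sg}{\mathfrak s}
\newcommand{\ug}{\mathfrak u}
\newcommand{\rg}{\mathfrak r}
\newcommand{\un}{\underline}
\newcommand{\up}{\uparrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}
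\DeclareMathOperator{\vol}{vol}

\title[Blob algebras via singular Soergel bimodules]{Blob algebras and cyclotomic KLR algebras\\ via singular Soergel bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Libedinsky and Plaza proved that the regular idempotent truncations of a generalized blob algebra have the graded dimensions of morphism spaces in the affine Hecke category. Bowman, Cox and Hazi turned this into an isomorphism of algebras, for regular weights and admissible parameters. We remove both restrictions. Over any commutative ring, the whole generalized blob algebra is the endomorphism algebra of a sum of singular Bott--Samelson objects. The same holds, in an anti-spherical quotient, for every cyclotomic KLR algebra of affine type $A$, of any level and any quantum characteristic $e\ge2$. It follows that all the graded decomposition numbers of these algebras are (anti-spherical) $p$-Kazhdan--Lusztig polynomials, for every prime $p$.
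\end{abstract}

\maketitle

\section{Introduction}

\subsection{Two gradings}
Modular representation theory in type $A$ carries two gradings of different origin. One comes from the KLR presentation of cyclotomic Hecke algebras \cite{BK1} and gives the graded decomposition numbers. The other comes from the Hecke category \cite{EW} and gives the $p$-Kazhdan--Lusztig polynomials $h^p_{x,w}$ \cite{JW}.

Libedinsky and Plaza \cite{LP} proposed that the two agree for the generalized blob algebras, which are quotients of cyclotomic KLR algebras. Their main theorem \cite[Theorem 1.3]{LP} concerns the idempotents attached to two regular weights in one orbit. It says that the subspace cut out by these idempotents has the graded dimension of a morphism space between Bott--Samelson objects. They conjectured that the multiplications agree too, and that the regular graded decomposition numbers are $p$-Kazhdan--Lusztig polynomials.

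\subsection{Earlier work}
Bowman, Cox and Hazi \cite{BCH} proved these conjectures, over $\Z$. More generally, they treat multipartitions with at most $h_m$ columns in the $m$-th component. Their isomorphism has two limits. It concerns a truncation to regular weights, and it needs an admissibility condition which forces $\sum_mh_m<e$. For singular weights of level two, Lobos, Plaza and Ryom-Hansen \cite{LPR} identified the truncated blob algebra with a subalgebra of a Bott--Samelson endomorphism algebra.

More is known about \emph{ungraded} multiplicities. Riche and Williamson obtained them for symmetric groups, first for at most $h<p$ columns \cite{RW1} and then in general \cite{RW2}. Elias and Losev \cite{EL} treated cyclotomic Hecke and Schur algebras. In characteristic zero the graded multiplicities were found in \cite{BK2,Bow}.

Here we describe the graded algebras themselves, with no truncation and no bound relating $e$ to the number of columns.

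\subsection{The singular anti-spherical category}\label{setup}
Fix $e\ge2$, $l\ge1$, a multicharge $\kappa\in\Z^l$, and positive integers $h_1,\dots,h_l$ with sum $h\ge2$ such that
\begin{equation}\label{window}
\kappa_1+h_1\le\kappa_2+h_2\le\dots\le\kappa_l+h_l\le\kappa_1+h_1+e .
\end{equation}
Every $\kappa$ is allowed, since one can take $h_m=N-\kappa_m$ with $N$ large. The admissibility condition of \cite{BCH} implies \eqref{window}.

Let $W$ be the group of permutations $w$ of $\Z$ with $w(j+h)=w(j)+h$ and $\sum_{j=1}^h(w(j)-j)=0$. It is the Coxeter group of type $\tilde A_{h-1}$, with simple reflections $S=\{s_j=(j\ j{+}1)\}$. It acts on
\[
R=\Z[z_1,\dots,z_h,\hbar],\qquad z_{j+h}:=z_j+\hbar,
\]
by $w(z_j)=z_{w(j)}$ and $w(\hbar)=\hbar$. The variables have degree $2$. Put $B_s=R\otimes_{R^s}R(1)$, and write $BS(\un w)$ for the tensor product attached to an expression $\un w$.

Cut $\{1,\dots,h\}$ into consecutive \emph{segments} of sizes $h_1,\dots,h_l$. Let $I\subset S$ consist of the $s_j$ with $j$ and $j+1$ in one segment. Let $\bS=\Z[\zeta_1,\dots,\zeta_l,\hbar]$, and let $g\mapsto\bar g$ be the map $R\to\bS$ sending the variables of the $m$-th segment to $\zeta_m$.

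A \emph{weight} is a function $a:\Z\to\Z$ with $a(j+h)=a(j)+e$. The group $W$ acts by $w\cdot a=a\circ w^{-1}$. Each orbit contains exactly one weakly increasing weight $f$, which we call \emph{fundamental}. Its stabilizer $W_f$ is a finite standard parabolic subgroup, with ring of invariants $R^f$. We write $x_a$ for the longest element with $x_a\cdot f=a$, and $\epsilon_k$ for the indicator function of $k+h\Z$.

Let $\HC^f$ be the category of graded $(R,R^f)$-bimodules which are summands of finite sums of shifts of restricted Bott--Samelson bimodules. Let $\NC^f$ be its quotient by the morphisms factoring through sums of objects $B_s\otimes_RZ$, with $s\in I$ and $Z\in\HC^f$. We write $\Hom_\NC$ for morphisms of all degrees in $\bigoplus_f\NC^f$. These are $\bS$-modules under left multiplication, because left multiplication by $z_j-z_{j+1}$ factors through $B_{s_j}\otimes_R-$.

Let $f$ be fundamental and $0\le i<e$. Let $k$ be the least integer with $f(k)=i$. Then $f'=f-\epsilon_k$ is fundamental, and we define an $(R^f,R^{f'})$-bimodule
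\begin{equation}\label{Fi}
F_i=R^{W_f\cap W_{f'}}(d),\qquad d=|f^{-1}(i-1)|.
\end{equation}
Its \emph{dot} is multiplication by $z_k$. If there is no such $k$ we put $F_i=0$.

Let $P_{\un h}(n)$ be the set of $l$-multipartitions of $n$ with at most $h_m$ columns in the $m$-th component. If $j$ is the $c$-th element of the $m$-th segment, put
\[
a_\lambda(j)=\kappa_m+c-1-(\text{length of column $c$ of }\lambda^{(m)}).
\]
This defines a weight $a_\lambda$, and we write $x_\lambda=x_{a_\lambda}$. Write $a_\varnothing=w\cdot f$ with $f$ fundamental and $w$ of minimal length, and fix a reduced expression $\un w$. Let $T_\varnothing\in\HC^f$ be the restriction of $BS(\un w)$, shifted by the length of the longest element of $W_f$. Finally, put
\[
T_\bi=T_\varnothing\otimes F_{i_1}\otimes\dots\otimes F_{i_n},\qquad T_n=\bigoplus_{\bi\in\{0,\dots,e-1\}^n}T_\bi .
\]

\subsection{The main results}
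Let $R^\kappa_n$ be the cyclotomic KLR algebra (Section \ref{klr}). Suppose that $l\ge2$ and that $0\le\kappa_1<\dots<\kappa_l<e$ are pairwise non-adjacent modulo $e$. The generalized blob algebra $B_{l,n}(\kappa)$ is then the quotient of $R_n^\kappa$ by the idempotents $e(\bi)$ with $i_2\equiv i_1+1$. We call this choice of $\kappa$, with all $h_m=1$, the \emph{blob case}. In it $I=\emptyset$, $\NC^f=\HC^f$ and $T_\varnothing=R$.

\begin{teo}\label{A}
Let $\Bbbk$ be a commutative ring, on which $\zeta_1,\dots,\zeta_l,\hbar$ act by zero. There is a surjective homomorphism of graded $\Bbbk$-algebras
\[
\Phi:R_n^\kappa\longrightarrow\Bbbk\otimes_\bS\End_\NC(T_n),\qquad e(\bi)\mapsto 1_{T_\bi},
\]
whose target is free of rank $\sum_{\lambda\in P_{\un h}(n)}|\Std(\lambda)|^2$.
\begin{enumerate}
\item In the blob case, $\Phi$ induces an isomorphism $B_{l,n}(\kappa)\cong\Bbbk\otimes_R\End(T_n)$.
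\item If $h_m\ge n$ for all $m$, then $\Phi$ is an isomorphism.
\end{enumerate}
\end{teo}

Theorem \ref{deformed} describes $\End_\NC(T_n)$ before specialization, for every $\un h$. Truncating (1) at regular weights gives back the blob theorems of \cite{LP} and \cite{BCH} (Remark \ref{regular}).

Define the anti-spherical $p$-Kazhdan--Lusztig polynomial
\[
n^p_{\lambda,\mu}=\sum_{u\in W_I}(-v)^{\ell(u)}h^p_{ux_\lambda,\,x_\mu}
\]
if $a_\lambda$ and $a_\mu$ are in one orbit, and put $n^p_{\lambda,\mu}=0$ otherwise. In the blob case the sum has the single term $h^p_{x_\lambda,x_\mu}$.

\begin{teo}\label{B}
Let $p$ be any prime and $\Bbbk=\F_p$.
\begin{enumerate}
\item In the blob case, the graded decomposition number $d^p_{\lambda,\mu}$ of $B_{l,n}(\kappa)$ equals $n^p_{\lambda,\mu}$ for all $\lambda,\mu$, regular or singular.
\item Choose the representatives of $\kappa$ modulo $e$ so that $\kappa_m-\kappa_{m+1}>2n^2$ for $m<l$, and choose any $\un h$ satisfying \eqref{window}. Let $S^\lambda$ and $D^\mu$ be the graded Specht and simple modules of $R_n^\kappa$. Then
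\[
[S^\lambda:D^\mu]_v=n^p_{\lambda,\mu}\qquad\text{for all }\lambda,\mu\in P_{\un h}(n)\text{ with }D^\mu\ne0 .
\]
\end{enumerate}
\end{teo}

For large $\un h$, part (2) gives the entire graded decomposition matrix. The case $l=1$, $e=p$ is that of the symmetric groups.

\subsection{About the proof}
We do not check the relations of the Hecke category. Before specialization, $\End_\NC(T_n)$ and the image of the KLR algebra are two orders in one product of matrix algebras. We show that they are equal by comparing determinants.

Several ingredients are borrowed. Actions of KLR algebras on singular Soergel bimodules appear in \cite{KL2,MT,EL}. The use of a large anti-spherical module as a finite model of Fock space follows \cite{EL}. Localizing the anti-spherical category over $\Z_p$ is an idea of Libedinsky and Williamson \cite{LW}. Proposition \ref{sum} is an anti-spherical version of Ryom-Hansen's determinant formula \cite{RH}. On the KLR side we use the basis of Hu and Mathas \cite{HM1} and a Gram determinant computation in the manner of \cite{JM,HM2}. Similar graded deformations occur in \cite{EM}.

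\subsection{Organization of the paper}
Section \ref{soergel} computes determinants of intersection forms. Section \ref{klr} constructs $\Phi$ and computes a determinant on the KLR side. Section \ref{alcove} expresses the first determinants in terms of tableaux. Section \ref{proofs} proves Theorems \ref{A} and \ref{B}.

\section{Intersection forms via Soergel calculus}\label{soergel}

From now on, unless we say otherwise, we fix a prime $p$ and extend scalars from $\Z$ to $\Z_p$, keeping the notation. Let $\K$ be the fraction field of $\bS$. Determinants are taken in $\K^\times/\Z_p^\times$. Finitely generated graded projective $\bS$-modules are graded free. We often omit the sign $\otimes$ between bimodules.

\subsection{The Hecke category}
The reflections of $W$ are the periodic transpositions $t=(j\ j')$ with $j<j'$ and $j\not\equiv j'\pmod h$. We have $tx>x$ if and only if $x^{-1}(j)<x^{-1}(j')$. Put $\alpha_t=z_j-z_{j'}$. Then $\bar\alpha_t=0$ if and only if $t\in W_I$. The letter $t$ always denotes a reflection.

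Let $J\subsetneq S$, with longest element $w_J$. The group $W_J$ is a product of symmetric groups permuting $h$ consecutive variables $z_j$, so the following classical facts apply. The ring $R$ has an $R^J$-basis $(g_u)_{u\in W_J}$ with $g_1=1$ and $\deg g_u=2\ell(u)$. The pairing $(g,g')\mapsto\partial_{w_J}(gg')$ given by the Demazure operator is perfect. Vandermonde's formula gives
\begin{equation}\label{vdm}
\det\big(u'(g_u)\big)_{u,u'\in W_J}=\pm\prod_{t\in W_J}\alpha_t^{|W_J|/2}.
\end{equation}

The bimodule $B_J=R\otimes_{R^J}R(\ell(w_J))$ is a summand of $BS(\un w_J)$ for every reduced expression $\un w_J=r_1\cdots r_k$. Indeed, map $g\otimes g'$ to $g\otimes1\otimes\dots\otimes1\otimes g'$. The trace $g_0\otimes\dots\otimes g_k\mapsto g_0\partial_{r_1}(g_1\partial_{r_2}(\cdots\partial_{r_k}g_k))$ defines a bilinear form on the ring $BS(\un w_J)$. It restricts to a perfect form on $B_J$, and the orthogonal complement is a sub-bimodule.

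Let $\HC$ be the category of summands of finite sums of shifts of Bott--Samelson bimodules. The action of $W$ on $R$ is faithful and each $\partial_s$ takes the value $1$. The preceding paragraph gives the braid morphisms required in \cite[Assumption 3.2]{Abe}. By Abe's theorem \cite{Abe}, $\HC$ is therefore equivalent to the diagrammatic Hecke category of \cite{EW} for this realization.

In particular, there is an isomorphism $\ch$ from the split Grothendieck group of $\HC$ to the Hecke algebra $H$, with $\ch B_s=\un H_s=H_s+v$ and $\ch X(1)=v\ch X$. The category is Krull--Schmidt. Its indecomposables $B_w$ have self-dual characters $\sum_xh^p_{x,w}H_x$, and $B_w$ is a summand of some $ZB_s$ only if $ws<w$ \cite{EW,JW}.

Since $B_JB_s\cong B_J(1)\oplus B_J(-1)$ for $s\in J$, and $B_J$ is a non-zero summand of $BS(\un w_J)$, we have
\[
\ch B_J=\un H_{w_J}=\sum_{u\in W_J}v^{\ell(w_J)-\ell(u)}H_u .
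\]

\subsection{Light leaves and localization}
Let $\NC$ be the quotient of $\HC$ by the objects $B_sZ$ with $s\in I$. Let ${}^IW$ be the set of minimal representatives for $W_I\backslash W$. A $01$-sequence for an expression $r_1\cdots r_k$, with Bruhat stroll $x_0,\dots,x_k$, is \emph{anti-spherical} if $x_{j-1}r_j\in{}^IW$ for all $j$.

\begin{teo}[{\cite[Theorem 5.3]{LW}}]\label{LW}
The double leaves indexed by pairs of anti-spherical sequences with the same end-point form an $\bS$-basis of $\Hom_\NC(BS(\un w),BS(\un w'))$.
\end{teo}

The hypotheses of \cite{LW} are independence of the simple roots and the parabolic property, and both hold here. Their main case is a field of characteristic zero, and they point out the use of $\Z_p$ in their introduction. The spanning argument does not depend on the coefficients, and independence can be checked over $\mathbb Q_p$.

Fix a reduced expression $\un x$ for each $x\in{}^IW$. For $X\in\HC$, let $C^x(X)$ and $C_x(X)$ be $\Hom_\NC(X,BS(\un x))$ and $\Hom_\NC(BS(\un x),X)$, modulo the morphisms factoring through objects $BS(\un w)$ with $w<x$. If $X$ is a Bott--Samelson object, the anti-spherical light leaves ending at $x$ and their flips are bases of these modules. Hence both modules are graded free for all $X$. Composition gives the intersection form $C^x(X)\times C_x(X)\to\bS$.

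The anti-spherical module is $\Z[v^{\pm1}]\otimes_{H_I}H$, where $H_s$ acts by $-v$ for $s\in I$. It has the basis $N_x=1\otimes H_x$, $x\in{}^IW$. Let $n_x(X)$ be the coefficient of $N_x$ in $1\otimes\ch X$, and let $m_x(X)$ be its value at $v=1$.

The graded ranks of $C^x(X)$ and $C_x(X)$ are respectively linear and antilinear in $\ch X$, and both equal $n_x(X)$ on Bott--Samelson objects. So the first is always $n_x(X)$, and the second is $n_x(X)$ when $\ch X$ is self-dual. Both modules have rank $m_x(X)$. We write $G_x(X)$ for the determinant of the intersection form, and put $V_x(X)=\K\otimes_\bS C_x(X)$.

A \emph{lattice} in a finite product of algebras $\End_\K(V)$ is the $\bS$-span of a $\K$-basis. Its \emph{volume} is the determinant of this basis against the matrix units. It does not depend on the bases of the spaces $V$, since conjugation has determinant one. If $L\subset L'$ are lattices then $\vol L/\vol L'\in\bS$, and $L=L'$ exactly when this ratio is a unit.

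\begin{pro}\label{loc}
Let $X\in\HC$. Then $\End_\NC(X)$ is a lattice in $\prod_x\End_\K V_x(X)$, and right multiplication by $g\in R$ acts on $V_x(X)$ by $\overline{x(g)}$. If $\Omega\subset{}^IW$ is upward closed, the image of $\End_\NC(X)$ in $\prod_{x\in\Omega}\End_\K V_x(X)$ is a lattice of volume $\prod_{x\in\Omega}G_x(X)^{m_x(X)}$.
\end{pro}

\begin{proof}
Refine the Bruhat order to a total order, and filter $\Hom_\NC(X,Y)$ according to the objects $BS(\un x)$ through which a morphism factors. By Theorem \ref{LW}, composition identifies the layers with $C_x(Y)\otimes_\bS C^x(X)$. This statement is additive in $X$ and $Y$, so it passes from Bott--Samelson objects to all objects.

Right multiplication by $g$ is central and acts on the layer $x$ by $\overline{x(g)}$. These characters of $R$ are distinct for distinct $x\in{}^IW$. Hence $\K\otimes\End_\NC(X)$ is the direct product of its layers. Each layer is then unital, so its intersection form is non-degenerate and the layer is $\End_\K V_x(X)$.

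A morphism factoring through $BS(\un w)$ kills $V_x(X)$ unless $x\le w$. The layers outside $\Omega$ thus act by zero on $\bigoplus_{x\in\Omega}V_x(X)$, and the others give a block triangular matrix. The diagonal block $C_x(X)\otimes C^x(X)$ has determinant $G_x(X)^{m_x(X)}$.
\end{proof}

So the Karoubi envelope of $\K\otimes\NC$ is split semisimple, and the $V_x$ are its multiplicity functors. Decomposing $X$ into simple objects gives, for $B\in\HC$, an isomorphism natural in $X$:
\begin{equation}\label{nat}
V_x(XB)\cong\bigoplus_{w\in{}^IW}V_w(X)^{\oplus c_{w,x}},\qquad\text{where }N_w\ch B=\sum_xc_{w,x}N_x\text{ at }v=1 .
\end{equation}

\subsection{A sum formula}
Extend $m_x(X)$ to all $x\in W$ by $m_{ux}=(-1)^{\ell(u)}m_x$ for $u\in W_I$. Then, for all $x\in W$ and $s\in S$,
\begin{equation}\label{mrec}
m_x(XB_s)=m_x(X)+m_{xs}(X).
\end{equation}

\begin{pro}\label{sum}
For $X\in\HC$ and $x\in{}^IW$ we have
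$\displaystyle G_x(X)=\prod_{t\notin W_I,\ tx>x}\bar\alpha_t^{\,m_{tx}(X)}$.
\end{pro}

\begin{proof}
Both sides are multiplicative in direct sums and unchanged by shifts, so we may assume that $X$ is a Bott--Samelson object. Both are $1$ for $X=R$. We pass from $X$ to $XB_s$.

Suppose first that $xs\notin{}^IW$, so that $xs=rx$ with $r\in I$. No anti-spherical sequence for $XB_s$ ends at $x$, so the left side is $1$. On the right, the exponent of $\bar\alpha_t$ is $m_{tx}(X)-m_{rtrx}(X)$. The involution $t\mapsto rtr$ preserves the index set and $\bar\alpha_t$. So the right side is $1$ as well.

Now let $x<xs$ both lie in ${}^IW$, and put $\beta=\overline{x(\alpha_s)}\ne0$. We claim that
\begin{equation}\label{Grec}
\begin{aligned}
G_x(XB_s)&=G_x(X)\,G_{xs}(X)\,\beta^{m_x(X)},\\
G_{xs}(XB_s)&=G_x(X)\,G_{xs}(X)\,\beta^{-m_{xs}(X)} .
\end{aligned}
\end{equation}
The products in the statement satisfy the same recursion, by \eqref{mrec} and the equality $\{t:tx>x\}=\{t:txs>xs\}\sqcup\{xsx^{-1}\}$. So it suffices to prove the claim.

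Let $w\in\{x,xs\}$. By \eqref{nat}, $V_w(XB_s)=V_w(X)\oplus V_{ws}(X)$. Let $\delta$ be the composite of the two dots $XB_s\to X\to XB_s$. The projection on the first summand is $\pi_0=\delta/\overline{w(\alpha_s)}$. Put $\pi_1=1-\pi_0$.

The light leaves from $XB_s$ to $w$ are of two types. Type $0$ consists of the $\phi_0\circ(L\otimes1)$ with $L$ a leaf to $w$, and type $1$ of the $\phi_1\circ(L\otimes1)$ with $L$ a leaf to $ws$. If $w=x$, those of type $0$ kill the second summand, because $V_{xs}(BS(\un x))=0$. If $w=xs$, those of type $1$ kill the first summand for the same reason. So the leaves form a block triangular matrix, and so do their flips. Therefore
\[
G_w(XB_s)=G_w(X)\,G_{ws}(X)\,c_0^{m_w(X)}c_1^{m_{ws}(X)},
\]
where $c_k$ is the scalar by which $\phi_k\pi_k\phi_k^{\rm flip}$ acts on $V_w(BS(\un w))$. Braid moves may be ignored, since a braid move followed by its flip is the identity modulo lower terms.

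If $w=x$, then $\phi_0$ is a dot and $\phi_1$ is the identity, so $c_0=\beta$ and $c_1=1$. If $w=xs$, then $\phi_1$ is the identity of $BS(\un x)B_s$ and $\phi_0$ is a trivalent vertex. To be precise about the two leaves of type $1$: the one with target $xs$ starts from $x$ and is an identity, while the one with target $x$ starts from $xs$ and is a cap, so its scalar must be computed. For the cap, $\phi_1\phi_1^{\rm flip}=0$ and $\phi_1\delta\phi_1^{\rm flip}=\beta$, which gives $c_1=-1$, equal to $1$ in $\K^\times/\Z_p^\times$. For the trivalent vertex, $\phi_0\delta\phi_0^{\rm flip}=1$, which gives $c_0=-\beta^{-1}$. In summary, $(c_0,c_1)=(\beta,-1)$ for $w=x$ and $(c_0,c_1)=(-\beta^{-1},1)$ for $w=xs$. This proves \eqref{Grec}.
\end{proof}

\subsection{Singular objects}
Let $f$ be fundamental with $W_f=W_J$. For $X\in\HC^f$ put $X^\up=X\otimes_{R^f}R$. It lies in $\HC$ because $B_J$ does. Induction and restriction commute with $B_s\otimes_R-$, so their adjunction descends to the quotient categories. It gives
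\begin{equation}\label{ind}
\Hom_\NC(X^\up,Y^\up)=\bigoplus_{u\in W_J}\Hom_\NC(X,Y)\,g_u .
\end{equation}

Call a weight \emph{dominant} if it is strictly increasing on each segment. This holds exactly when all $x$ with $x\cdot f=a$ lie in ${}^IW$. For dominant $a$, write $V_a(X)$, $n_a(X)$, $m_a(X)$ and $G_a(X)$ for the invariants of $X^\up$ at $x_a$.

\begin{pro}\label{sing}
Let $X,Y\in\HC^f$ and $A=\End_\NC(X)$.
\begin{enumerate}
\item Let $x\in{}^IW$ and $a=x\cdot f$. The $A$-module $V_x(X^\up)$ is isomorphic to $V_a(X)$ if $a$ is dominant, and is zero otherwise.
\item $A$ is a lattice in $\prod_a\End_\K V_a(X)$, the product being over dominant weights. Let $\Omega$ be a set of weights such that $\{x:x\cdot f\in\Omega\}$ is upward closed. Then the image $A^\Omega$ of $A$ in the factors with $a\in\Omega$ is a lattice of volume $\prod_{a\in\Omega}G_a(X)^{m_a(X)}$.
\item If $\ch Y^\up$ is self-dual, then $\Hom_\NC(X,Y)$ has graded rank $\sum_an_a(X)n_a(Y)$.
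\end{enumerate}
\end{pro}

\begin{proof}
(1) For $s\in J$ we have $X^\up B_s\cong X^\up(1)\oplus X^\up(-1)$, naturally in $X$. By \eqref{nat}, $V_x^{\oplus2}\cong V_x\oplus V_{xs}$ if $xs\in{}^IW$, and $V_x=0$ otherwise. The assertion follows from the Krull--Schmidt theorem by moving through the coset $xW_J$. The same isomorphism gives, for dominant $a=x\cdot f$,
\begin{equation}\label{ncoset}
n_x(X^\up)=v^{\ell(x_a)-\ell(x)}n_a(X).
\end{equation}

(2) Let $\tilde A^\Omega$ be the image of $\End_\NC(X^\up)$ in the factors with $x\cdot f\in\Omega$. By \eqref{ind} and (1), it is the image of $(A^\Omega)^{\oplus W_J}$ under the linear map
\[
(\phi_u)_u\longmapsto\Big(\sum_u\overline{x(g_u)}\,\phi_u|_{V_{x\cdot f}}\Big)_x .
\]
By \eqref{vdm}, this map has determinant
\[
D=\prod_{a\in\Omega}\ \prod_{t\cdot a=a}\bar\alpha_t^{\,m_a(X)^2|W_J|/2}.
\]
It is non-zero, because no reflection of $W_I$ fixes a dominant weight. So $A^\Omega$ is graded projective of full rank, hence a lattice, and $\vol\tilde A^\Omega=D\,(\vol A^\Omega)^{|W_J|}$.

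If $t$ does not fix $a=x\cdot f$, the condition $tx>x$ depends only on $a$. Also $m_{tx}(X^\up)$ depends only on $t\cdot a$, by \eqref{mrec}. Proposition \ref{sum} thus gives
\[
G_x(X^\up)=G_a(X)\prod_{t\cdot a=a,\ tx>x}\bar\alpha_t^{\,m_a(X)}.
\]
Each $t$ fixing $a$ satisfies $tx>x$ for half of the $x$ in the coset. By Proposition \ref{loc}, $\vol\tilde A^\Omega=D\prod_aG_a(X)^{m_a(X)|W_J|}$. The group $\K^\times/\Z_p^\times$ has no torsion, so the formula follows. The map $A\to\prod_a\End_\K V_a(X)$ is injective by \eqref{ind} and Proposition \ref{loc}.

(3) The left side of \eqref{ind} has graded rank $\sum_xn_x(X^\up)n_x(Y^\up)$. Use \eqref{ncoset} and divide by $\sum_uv^{2\ell(u)}$.
\end{proof}

\section{KLR algebras act on singular bimodules}\label{klr}

\subsection{A deformed KLR algebra}
Residues are represented by $0,\dots,e-1$. Put
\[
P_{ij}(y,y')=\begin{cases}y-y'+\delta_{i,0}\hbar&\text{if }j\equiv i-1,\\1&\text{otherwise.}\end{cases}
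\]
Put $Q_{ij}(y,y')=P_{ij}(y,y')P_{ji}(y',y)$ for $i\ne j$, and $Q_{ii}=0$. Let $\sigma_k=(k\ k{+}1)\in\mathfrak S_n$ and $\partial_kg=(g-\sigma_kg)/(y_k-y_{k+1})$.

The $\Z[\hbar]$-algebra $\RC_n$ is generated by orthogonal idempotents $e(\bi)$ with sum $1$, elements $y_1,\dots,y_n$ commuting with them and with each other, and elements $\psi_1,\dots,\psi_{n-1}$. The remaining relations are $\psi_ke(\bi)=e(\sigma_k\bi)\psi_k$, $\psi_k\psi_{k'}=\psi_{k'}\psi_k$ for $|k-k'|>1$, and, for polynomials $g$,
\begin{align*}
(\psi_kg-\sigma_k(g)\psi_k)e(\bi)&=\delta_{i_k,i_{k+1}}\partial_k(g)e(\bi),\\
\psi_k^2e(\bi)&=Q_{i_ki_{k+1}}(y_k,y_{k+1})e(\bi),\\
(\psi_k\psi_{k+1}\psi_k-\psi_{k+1}\psi_k\psi_{k+1})e(\bi)&=\delta_{i_k,i_{k+2}}\frac{Q_{i_ki_{k+1}}(y_k,y_{k+1})-Q_{i_ki_{k+1}}(y_{k+2},y_{k+1})}{y_k-y_{k+2}}e(\bi).
\end{align*}
We have $\deg y_k=2$ and $\deg\psi_ke(\bi)=-c_{i_ki_{k+1}}$, where $(c_{ij})$ is the Cartan matrix of type $\tilde A_{e-1}$. The algebra $R_n^\kappa$ is obtained by imposing $\hbar=0$ and $y_1^{\#\{m\,:\,\kappa_m\equiv i_1\}}e(\bi)=0$. These are the signs of \cite{LP}. Replacing $\psi_k$ by $-\psi_k$ gives those of \cite{BK1}.

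The algebra $\RC_n$ acts faithfully on $\bigoplus_\bi\Z[\hbar][y_1,\dots,y_n]1_\bi$ \cite{KL1,Rou}, by
\begin{equation}\label{pol}
\psi_k(g1_\bi)=\begin{cases}\partial_k(g)1_\bi&\text{if }i_k=i_{k+1},\\P_{i_{k+1}i_k}(y_k,y_{k+1})\,\sigma_k(g)1_{\sigma_k\bi}&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The action}
Let $F_\bi=F_{i_1}\cdots F_{i_n}$, starting from a fundamental weight $f_0$ and passing through $f_1,\dots,f_n$.

\begin{lem}\label{action}
The graded algebra $\RC_n$ acts on $\bigoplus_\bi F_\bi$ by bimodule maps, with $e(\bi)$ the projection on $F_\bi$ and $y_k$ the dot of the $k$-th factor.
\end{lem}

\begin{proof}
The $k$-th factor is the ring $R^{f_{k-1}}[y_k]/\prod_{f_{k-1}(j)=i_k}(y_k-z_j)$. So $F_\bi$ is a quotient of $R^{f_0}[y_1,\dots,y_n]$, and it is free over $R^{f_0}$ of rank $\prod_k|f_{k-1}^{-1}(i_k)|$.

This rank is the number of \emph{paths} of residue $\bi$. A path is a sequence of integers $\pi=(j_1,\dots,j_n)$ such that the weights $a_0=f_0$ and $a_k=a_{k-1}-\epsilon_{j_k}$ satisfy $a_{k-1}(j_k)=i_k$. Choose $w_k\in W$ with $w_k\cdot f_{k-1}=a_{k-1}$ and $w_k\cdot f_k=a_k$, and put
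\[
\mathrm{ev}_\pi(g_1\otimes\dots\otimes g_n)=\prod_kw_k(g_k)\in R .
\]
This $R^{f_0}$-algebra map sends $y_k$ to $z_{j_k}$, and its restriction to $R^{f_n}$ depends only on $a_n$. The maps $\mathrm{ev}_\pi$ are distinct, hence linearly independent, hence jointly injective on $F_\bi$.

Let $g$ be an element of the polynomial representation with coefficients in $R^{f_0}$, and let $\pi$ be a path of residue $\bi$. Suppose that $j_k\not\equiv j_{k+1}\pmod h$. Then $\sigma_k\pi$ is a path with the same end-point. By \eqref{pol}, $\mathrm{ev}_\pi(\psi_kg)$ is a linear combination of $\mathrm{ev}_\pi(g)$ and $\mathrm{ev}_{\sigma_k\pi}(g)$, with coefficients independent of $g$. If instead $j_k\equiv j_{k+1}$, then $i_{k+1}\equiv i_k-1$ and $P_{i_ki_{k+1}}(z_{j_k},z_{j_{k+1}})=0$, so $\mathrm{ev}_\pi(\psi_kg)=0$. Therefore $\psi_k$ descends to $\bigoplus F_\bi$ and commutes with the right action.

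It remains to check the degree of a crossing $(i,j)\to(j,i)$ with $i\ne j$. It raises the total shift in \eqref{Fi} by $\delta_{i\equiv j-1}-\delta_{j\equiv i-1}$, and $\deg P_{ji}=2\delta_{i\equiv j-1}$. Its degree is thus $\delta_{i\equiv j-1}+\delta_{j\equiv i-1}=-c_{ij}$.
\end{proof}

Put $\RC_n^\bS=\bS\otimes_{\Z[\hbar]}\RC_n$. Tensoring with $T_\varnothing$ gives a graded homomorphism
\[
\Phi:\RC_n^\bS\longrightarrow\End_\NC(T_n),
\]
which is defined over $\Z$.

\subsection{Tableaux and seminormal modules}
The box $b$ in row $r$ and column $c$ of component $m$ has content $\ct(b)=\kappa_m+c-r$ and residue $\ct(b)\bmod e$. It lies on the \emph{diagonal} $(\ct(b),m)$. Put
\[
\xi(b)=\zeta_m-\lfloor\ct(b)/e\rfloor\hbar .
\]
The residue and $\xi(b)$ depend only on the diagonal, and together they determine it. We use two orders on diagonals:
\begin{align*}
(q',m')\prec(q,m)&\iff q'<q,\text{ or }q'=q\text{ and }m'>m;\\
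(q',m')\prec'(q,m)&\iff m'>m,\text{ or }m'=m\text{ and }q'<q.
\end{align*}

Let $b$ be a removable box of a multipartition $\lambda$. Consider the addable and the removable boxes $b'\prec b$ of $\lambda$ with the residue of $b$, with no bound on the number of columns. Put
\[
\gamma(\lambda,b)=\frac{\prod_{b'\text{ addable}}(\xi(b)-\xi(b'))}{\prod_{b'\text{ removable}}(\xi(b)-\xi(b'))}.
\]
For a standard tableau $\tg$, let $b_k$ be the box containing $k$ and $\lambda_k$ the shape occupied by $1,\dots,k$. Let $\bi^\tg$ be the sequence of residues of the $b_k$. Put $\gamma_\tg=\prod_k\gamma(\lambda_k,b_k)$ and $\deg\tg=\frac12\deg\gamma_\tg$. Define $\gamma'_\tg$ and $\deg'\tg$ in the same way, using $\prec'$. Thus $\deg'$ is the degree of \cite{BKW}.

Call a module over $\K\otimes\RC_n^\bS$ \emph{seminormal of shape $\lambda$} if it has a basis $(\omega_\tg)_{\tg\in\Std(\lambda)}$ with
\[
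e(\bi^\tg)\omega_\tg=\omega_\tg,\qquad y_k\omega_\tg=\xi(b_k)\omega_\tg .
\]
Distinct standard tableaux give distinct systems of eigenvalues.

List the rows of a multipartition component by component, and let $\rg^\lambda$ be the tableau which fills the rows of $\lambda$ in this order. For each $\tg\in\Std(\lambda)$, fix a reduced expression $\sigma_{k_1}\cdots\sigma_{k_d}$ of the permutation taking $\rg^\lambda$ to $\tg$. The intermediate tableaux are standard, and each $\sigma_k$ is applied to a tableau in which $k$ is in an earlier row than $k+1$.

\begin{lem}\label{unique}
Any two seminormal modules of shape $\lambda$ are isomorphic.
\end{lem}

\begin{proof}
Put $\varphi_ke(\bi)=(\psi_k(y_k-y_{k+1})-1)e(\bi)$ if $i_k=i_{k+1}$, and $\varphi_ke(\bi)=\psi_ke(\bi)$ otherwise. By \eqref{pol}, the $\varphi_k$ satisfy the braid relations and $\varphi_kg=\sigma_k(g)\varphi_k$. Moreover $\varphi_k^2e(\bi)$ is $e(\bi)$ if $i_k=i_{k+1}$, and is $Q_{i_ki_{k+1}}(y_k,y_{k+1})e(\bi)$ otherwise.

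Comparing eigenvalues, we see that $\varphi_k\omega_\tg=0$ if $\sigma_k\tg$ is not standard, and that $\varphi_k\omega_\tg\in\K\omega_{\sigma_k\tg}$ otherwise. In the second case $\varphi_k^2\omega_\tg\ne0$, since two addable boxes in one component never have adjacent contents. So we may normalize $\omega_\tg=\varphi_{k_1}\cdots\varphi_{k_d}\omega_{\rg^\lambda}$. The relations above then determine the action of every $\varphi_k$. They also determine $\psi_k$, because $y_k-y_{k+1}$ acts invertibly when $i_k=i_{k+1}$.
\end{proof}

\subsection{A lattice in the KLR algebra}
In this subsection $\lambda$ runs over all $l$-multipartitions of $n$, and $m_\lambda=|\Std(\lambda)|$. Put
\[
\Gamma=\prod_\lambda\prod_{\tg\in\Std(\lambda)}\gamma_\tg^{m_\lambda},\qquad
\Gamma'=\prod_\lambda\prod_{\tg\in\Std(\lambda)}(\gamma'_\tg)^{m_\lambda}.
\]

\begin{pro}\label{lattice}
Let $V_\lambda$ be seminormal of shape $\lambda$ for each $\lambda$. The image of $\RC_n^\bS$ in $\prod_\lambda\End_\K V_\lambda$ contains a lattice of volume $\Gamma'$.
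\end{pro}

\begin{proof}
Fix $\lambda$, and let $\rg=\rg^\lambda$ have boxes $b_k$ and shapes $\lambda_k$. Put
\[
y_\lambda=e(\bi^\rg)\prod_k\prod_{b'}(y_k-\xi(b')),
\]
where $b'$ runs over the addable boxes of $\lambda_k$ with $b'\prec'b_k$ and with the residue of $b_k$. No removable box of $\lambda_k$ is $\prec'b_k$, so $y_\lambda\omega_\rg=\gamma'_\rg\omega_\rg$.

Let $\ug\ne\rg$ be a standard tableau of any shape with $y_\lambda\omega_\ug\ne0$. Let $k$ be the first entry placed differently in $\ug$ and $\rg$. Its box in $\ug$ has the residue of $b_k$ and is not $\prec'b_k$. So it lengthens a row earlier than that of $b_k$, and all such rows of $\lambda$ are already full. Thus the shape of $\ug$ is lexicographically greater than $\lambda$. In particular $y_\lambda$ has rank one on $V_\lambda$ and kills $V_\mu$ for smaller $\mu$.

Put $\psi_\tg=\psi_{k_1}\cdots\psi_{k_d}$ and $\psi_\tg^*=\psi_{k_d}\cdots\psi_{k_1}$. By the proof of Lemma \ref{unique}, $\psi_k\omega_\ug\in\K\omega_\ug+\K\omega_{\sigma_k\ug}$. Writing $\omega^*_\tg$ for the dual basis, we get
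\[
\psi_\tg\omega_\rg=\beta_\tg^+\omega_\tg+\cdots,\qquad\omega_\rg^*\circ\psi_\tg^*=\beta_\tg^-\omega_\tg^*+\cdots,
\]
where the omitted terms belong to shorter permutations. We claim that $\gamma'_\rg\beta_\tg^+\beta_\tg^-=\pm\gamma'_\tg$.

Consider one step $\ug\to\sigma_k\ug$, where $k$ and $k+1$ occupy boxes $b$ and $b'$ of $\ug$, with residues $i$ and $i'$. Then $b'\prec'b$. The step multiplies $\beta^+\beta^-$ by
\begin{equation}\label{step}
-(\xi(b)-\xi(b'))^{-2}\quad\text{if }i=i',\qquad Q_{ii'}(\xi(b),\xi(b'))\quad\text{if }i\ne i'.
\end{equation}
Adding $b'$ to a shape changes the number of addable minus removable boxes by $-2$ on the diagonal of $b'$, and by $+1$ on each of the two neighbouring diagonals. These three diagonals are $\prec'b$, because $b$ and $b'$ are addable to one shape. For the same reason, none of the three diagonals affected by adding $b$ is $\prec'b'$. So only the factor of $b$ changes, and $\gamma'_{\sigma_k\ug}/\gamma'_\ug$ equals \eqref{step} up to sign. This proves the claim.

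The elements $\psi_\sg y_\lambda\psi_\tg^*$, for $\sg,\tg\in\Std(\lambda)$, therefore give a block triangular matrix. The block of $\lambda$ has determinant
\[
(\gamma'_\rg)^{m_\lambda^2}\prod_\tg(\beta_\tg^+\beta_\tg^-)^{m_\lambda}=\pm\prod_\tg(\gamma'_\tg)^{m_\lambda}.\qedhere
\]
\end{proof}

\begin{lem}\label{orders}
If $\Gamma'/\Gamma$ lies in $\bS$, then it is a unit.
\end{lem}

\begin{proof}
Consider the valuation of $\K$ at the prime $p$ of $\bS$. A factor $\xi(b)-\xi(b')$ with $b,b'$ in different components has valuation zero, and the two orders agree inside a component. So $\Gamma'/\Gamma$ has valuation zero. It is homogeneous, and it remains to show that its degree is zero.

The degree of $\Gamma$ is the derivative at $v=1$ of $\sum_\lambda(\sum_\tg v^{\deg\tg})^2$, and similarly for $\Gamma'$. The usual Fock space computation shows that this sum is the same for both orders. Namely, for either order, let $U_i$ be the operator on the span of all multipartitions which adds a box $b$ of residue $i$ with coefficient $v^{\frac12\deg\gamma(\lambda,b)}$, where $\lambda$ is the new shape. Let $U_i^*$ be its transpose. Then
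\[
U_i^*U_j\,\mu=v^{-c_{ij}}U_jU_i^*\,\mu+\delta_{ij}\frac{1-v^{2d_i(\mu)}}{1-v^2}\,\mu,
\]
where $d_i(\mu)$ is the number of addable minus removable boxes of residue $i$. The off-diagonal entries follow from the rule $(+1,-2,+1)$ in the previous proof, since both orders are invariant under shifting all contents by one. The diagonal entry is a telescoping sum.

The integer $d_i(\mu)$ depends only on $\kappa$ and the residues of the boxes of $\mu$. So this relation and $U_i^*\varnothing=0$ determine the squared norm of $(\sum_iU_i)^n\varnothing$, which is the sum in question.
\end{proof}

\section{Alcove geometry}\label{alcove}

We now compute the invariants of Section \ref{soergel} for $T_n$. Let $\theta$ be the weight equal to $\kappa_m+h_m-1$ on the $m$-th segment. Condition \eqref{window} says that $\theta$ is fundamental. The weights $a_\lambda$ are exactly the dominant weights $a$ with $a(j)\le\theta(j)$ for all $j$.

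\subsection{Two combinatorial lemmas}
\begin{lem}\label{convex}
Let $f$ and $\eta$ be fundamental weights and $\chi$ a convex function. Then $\sum_{j=1}^h\chi\big((x\cdot f)(j)-\eta(j)\big)$ is weakly increasing in $x$ for the Bruhat order.
\end{lem}

\begin{proof}
Let $t=(j\ j')$ with $tx<x$, and put $a=x\cdot f$. Then $a(j)\ge a(j')$ and $\eta(j)\le\eta(j')$. Passing to $tx$ replaces the two values $a(j)-\eta(j)$ and $a(j')-\eta(j')$ of the periodic function $a-\eta$ by two values lying between them, with the same sum.
\end{proof}

\begin{lem}\label{dict}
Let $\lambda\in P_{\un h}(n)$ and $a=a_\lambda$. Let $b$ be a removable box in the column corresponding to $k\in\{1,\dots,h\}$, so that $q=\ct(b)=a(k)+1$. Then
\[
\gamma(\lambda,b)=\frac{\prod_{j>k,\ a(j)=q}(\bar z_k-\bar z_j)}{\prod_{j>k,\ a(j)=q-1}(\bar z_k-\bar z_j)},
\]
and none of the reflections $(k\ j)$ occurring here lies in $W_I$.
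\end{lem}

\begin{proof}
Let $b$ be in component $m$. The segment of $k$ contributes nothing, since $a+\epsilon_k$ is dominant. The translate by $rh$ of the $m'$-th segment lies to the right of $k$ exactly when $(q',m')\prec(q,m)$, where $q'=q-re$. On this translate, $\bar z_k-\bar z_j=\xi(b)-\xi(b')$ for any box $b'$ on the diagonal $(q',m')$.

For such a translate, \eqref{window} gives $q'\le\kappa_{m'}+h_{m'}-1$. In this range, the diagonal $(q',m')$ carries an addable box exactly when $q'$ is a value of $a$ on the $m'$-th segment and $q'-1$ is not. It carries a removable box exactly when $q'-1$ is a value and $q'$ is not. If both are values, the two factors cancel.
\end{proof}

\subsection{Characters and eigenvalues}
\begin{pro}\label{char}
The character of $T_\bi^\up$ is self-dual. We have $V_a(T_n)=0$ unless $a=a_\lambda$ with $\lambda\in P_{\un h}(n)$. In that case $V_{a}(T_n)$ is seminormal of shape $\lambda$, and
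\[
n_{a}(T_\bi)=\sum_{\tg\in\Std(\lambda),\ \bi^\tg=\bi}v^{\deg\tg}.
\]
\end{pro}

\begin{proof}
For a weight $a$ in the orbit of $f$, put $M_a=\sum_{x\cdot f=a}v^{\ell(x_a)-\ell(x)}H_x$. By Proposition \ref{sing}(1) and \eqref{ncoset}, $1\otimes\ch X^\up=\sum_an_a(X)\otimes M_a$, summed over dominant $a$. If $s\in I$ fixes $a$, then $H_sM_a=v^{-1}M_a$, so $1\otimes M_a=0$.

The character of $T_\varnothing^\up$ is self-dual, and is $H_{x_\varnothing}$ plus lower terms. Let $a$ be dominant with $x_a\le x_\varnothing$. Lemma \ref{convex}, with $\eta=\theta$ and $\chi=\max(\cdot,0)$, shows that $a\le\theta$ pointwise. So $a=a_\lambda$ for some $\lambda$. The sum $a(1)+\dots+a(h)$ is constant on orbits, so $\lambda=\varnothing$. This proves the case $n=0$.

Now let $X\in\HC^f$ and let $f'=f-\epsilon_{k_0}$ be as in \eqref{Fi}. Write $W_{f'}=W_{J'}$ and $W_f\cap W_{f'}=W_L$. The group $W_L$ is the stabilizer of $k_0$ in both $W_f$ and $W_{f'}$, and $d=\ell(w_{J'})-\ell(w_L)$. Decomposing $R$ over $R^L$ gives
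\begin{equation}\label{FB}
X^\up B_{J'}\cong\bigoplus_{u\in W_L}(XF_i)^\up\big(\ell(w_L)-2\ell(u)\big).
\end{equation}
The same decomposition shows that $XF_i\in\HC^{f'}$. By \eqref{FB}, $\ch(XF_i)^\up=\ch X^\up\cdot\un H_{w_{J'}}/\pi_L$, where $\pi_L=\sum_uv^{\ell(w_L)-2\ell(u)}$. This operation preserves self-duality.

The coset $\{x:x\cdot f=a\}$ splits into $W_L$-cosets according to $k=x(k_0)\in a^{-1}(i)$. The longest element of such a $W_L$-coset is shorter than $x_a$ by $\#\{j>k:a(j)=i\}$. Its shortest element is longer than the shortest element of its $W_{J'}$-coset by $\#\{j>k:a(j)=i-1\}$. Therefore
\[
M_a\,\un H_{w_{J'}}/\pi_L=\sum_{a(k)=i}v^{\#\{j>k\,:\,a(j)=i\}-\#\{j>k\,:\,a(j)=i-1\}}M_{a-\epsilon_k}.
\]
If $a=a_\mu$, then either $a-\epsilon_k$ is fixed by an element of $I$, or it corresponds to adding a box of residue $i$ to $\mu$. Lemma \ref{dict} identifies the exponent, and the character formula follows by induction.

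Finally, apply \eqref{nat} to \eqref{FB} at a dominant weight $a$ in the orbit of $f'$. We get
\[
V_a(XF_i)^{\oplus|W_L|}\cong\bigoplus_{w\cdot f'=a}V_w(X^\up),
\]
compatibly with $\End_\NC(X)$ and with the dot. On the summand $w$ the dot acts by $\bar z_k$, where $k=w(k_0)$, and we have $w\cdot f=a+\epsilon_k$. Each $k\in a^{-1}(i-1)$ occurs $|W_L|$ times. If $a=a_\lambda$ and $a+\epsilon_k=a_{\lambda-b}$, then $\bar z_k=\xi(b)$. By induction, the systems of eigenvalues of the $e(\bi)$ and the $y_k$ on $V_{a_\lambda}(T_n)$ are those of the standard tableaux of shape $\lambda$, each occurring once. They are distinct, so there is a basis of eigenvectors.
\end{proof}

\subsection{The determinants}
\begin{pro}\label{gram}
For $\lambda\in P_{\un h}(n)$ we have $G_{a_\lambda}(T_n)=\prod_{\tg\in\Std(\lambda)}\gamma_\tg$.
\end{pro}

\begin{proof}
For any weight $a=x\cdot f$, let $m_n(a)$ be $m_x(X^\up)$, where $X$ is the part of $T_n$ in $\HC^f$. By \eqref{mrec} it does not depend on $x$. The function $m_n$ has finite support and is alternating under $W_I$. Write $a^k=a+\epsilon_k$. Then
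\[
m_n(a)=\sum_{k=1}^hm_{n-1}(a^k).
\]
Indeed, this holds for dominant $a$ by Proposition \ref{char}, and both sides are alternating.

Write $\K^\times/\Z_p^\times$ additively, let $[t]$ be the class of $\bar\alpha_t$, and put
\[
g_n(a)=\sum_{t=(j\,j')\notin W_I,\ a(j)<a(j')}m_n(t\cdot a)\,[t].
\]
For dominant $a$ this is the class of $G_a(T_n)$, by Proposition \ref{sum}. If $r\in I$ fixes $a$, the involution $t\mapsto rtr$ shows that $g_n(a)=0$.

We have $g_0(a_\varnothing)=0$. Indeed, a reflection outside $W_I$ which moves a weight changes the multiset of its values on some segment, so it does not send $a_\varnothing$ into $W_I\cdot a_\varnothing$.

Let $a=a_\lambda$ and $n>0$. Substitute $m_n(t\cdot a)=\sum_km_{n-1}(t\cdot a^k)$ in $g_n(a)$, and compare with $\sum_kg_{n-1}(a^k)$. The conditions $a(j)<a(j')$ and $a^k(j)<a^k(j')$ differ in two cases.
\begin{itemize}
\item If $k\equiv j$ and $a(j')=a(j)+1$, only the first holds, and $t\cdot a^k=a^j$.
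\item If $k\equiv j'$ and $a(j')=a(j)$, only the second holds, and again $t\cdot a^k=a^j$.
\end{itemize}
Omitting the reflections in $W_I$, we obtain
\[
g_n(a)=\sum_{k=1}^h\bigg(g_{n-1}(a^k)+m_{n-1}(a^k)\Big(\sum_{\substack{j>k\\a(j)=a(k)+1}}[(k\ j)]-\sum_{\substack{j>k\\a(j)=a(k)}}[(k\ j)]\Big)\bigg).
\]
If $a^k$ is not of the form $a_{\lambda-b}$, then either it is fixed by an element of $I$, or it is dominant with $V_{a^k}(T_{n-1})=0$. In both cases the $k$-th term vanishes. By Lemma \ref{dict}, the other terms give
\[
G_{a_\lambda}(T_n)=\prod_{b\text{ removable}}G_{a_{\lambda-b}}(T_{n-1})\,\gamma(\lambda,b)^{|\Std(\lambda-b)|}.
\]
The product $\prod_\tg\gamma_\tg$ satisfies the same recursion.
\end{proof}

\begin{exa}
Take $l=1$, $\kappa=0$, $e=h=2$ and $\lambda=(2,2,1)$. The weight $a_\lambda=(-3,-1)$ is singular. The only other partition in $P_{\un h}(5)$ with weight in this orbit is $(1^5)$, with weight $(-5,1)$. The reflection $(2\ 5)$ sends $a_\lambda$ to $(-5,1)$, and $(1\ 4)$ sends it to $(1,-5)$. So $G_{a_\lambda}(T_5)=2\hbar/\hbar=2$. This agrees with the fact that $S^{(2,2,1)}$ is simple for $e=2$ in characteristic zero, but not in characteristic two.
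\end{exa}

\section{Proof of the main theorems}\label{proofs}

\subsection{The deformed isomorphism}
Write $V_\lambda=V_{a_\lambda}(T_n)$.

\begin{teo}\label{deformed}
The map $\Phi:\RC_n^\bS\to\End_\NC(T_n)$ is surjective. Its kernel is the common annihilator of the seminormal modules $V_\lambda$ with $\lambda\in P_{\un h}(n)$. The $\bS$-module $\Hom_\NC(T_\bi,T_\bj)$ is free of graded rank
\[
\sum_{\lambda\in P_{\un h}(n)}\ \sum_{\substack{\sg,\tg\in\Std(\lambda)\\ \bi^\sg=\bj,\ \bi^\tg=\bi}}v^{\deg\sg+\deg\tg}.
\]
\end{teo}

\begin{proof}
Put $A=\End_\NC(T_n)$. The kernel and the graded rank are given by Propositions \ref{sing} and \ref{char}. With Proposition \ref{gram}, they also show that $A$ is a lattice in $\prod_{\lambda\in P_{\un h}(n)}\End_\K V_\lambda$ of volume
\begin{equation}\label{volA}
\prod_{\lambda\in P_{\un h}(n)}\ \prod_{\tg\in\Std(\lambda)}\gamma_\tg^{m_\lambda}.
\end{equation}

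\emph{Step 1.} Suppose that $h_m\ge n$ for all $m$. Then $\vol A=\Gamma$. By Proposition \ref{lattice}, the image of $\Phi$ contains a lattice $L\subset A$ of volume $\Gamma'$. So $\Gamma'/\Gamma\in\bS$, and this ratio is a unit by Lemma \ref{orders}. Hence $L=A$.

\emph{Step 2.} In general, put $h'_m=h_m+n$ and keep $\kappa$. Condition \eqref{window} still holds. Let $A'$ and $a'_\lambda$ be the algebra and the weights for $\un h'$. By Step 1, $\RC_n^\bS\to A'$ is surjective.

Let $\eta$ be the weight for $\un h'$ equal to $\kappa_m+h_m-1$ on the $m$-th segment. It is fundamental by \eqref{window}. Let $\nu(a)$ be the sum of $\max(a(j)-\eta(j),0)$ over one period, and put $\Omega=\{a:\nu(a)\ge\nu(a'_\varnothing)\}$. By Lemma \ref{convex}, Proposition \ref{sing}(2) applies to $\Omega$.

A column $c\le h_m$ of component $m$ contributes zero to $\nu(a'_\lambda)$. A column $c>h_m$ contributes at most $c-h_m$, with equality exactly when it is empty. So $a'_\lambda\in\Omega$ if and only if $\lambda\in P_{\un h}(n)$.

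The seminormal modules for $\un h$ and $\un h'$ are isomorphic, by Lemma \ref{unique}. Thus the image of $\Phi$ is identified with $(A')^\Omega$. The elements $\gamma_\tg$ do not depend on $\un h$, so this lattice has volume \eqref{volA}. It is contained in $A$, and therefore equals $A$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Return to coefficients in $\Z$, and put $E=\Z\otimes_\bS\End_\NC(T_n)$. Its graded pieces are finitely generated. Morphism spaces between our bimodules, and the ideals defining $\NC^f$, commute with the flat extension $\Z\to\Z_p$. Theorem \ref{deformed}, applied for every $p$, shows that $E$ is free of the stated rank and that $\RC_n\to E$ is onto.

Let $b^{(m)}$ be the first box of component $m$. The element $\prod_{\kappa_m\equiv i_1}(y_1-\xi(b^{(m)}))e(\bi)$ kills every seminormal module, and it specializes to the cyclotomic relation. So we obtain a surjection $R_n^\kappa\to E$.

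In the blob case, a standard tableau of shape in $P_{\un h}(n)$ has $i_1=\kappa_m$ for some $m$. Then $i_2\equiv\kappa_m-1$, or $i_2=\kappa_{m'}$ with $m'\ne m$. Neither is congruent to $i_1+1$, since $\kappa$ is adjacency-free and hence $e\ge4$. So the surjection factors through $B_{l,n}(\kappa)$.

Over $\F_p$, the blob algebra has dimension $\sum_{\lambda\in P_{\un h}(n)}|\Std(\lambda)|^2$, by the cellular basis of \cite{Bow} (see \cite[Proposition 3.10]{LP}). Over any field, $R_n^\kappa$ has dimension $l^nn!=\sum_\lambda|\Std(\lambda)|^2$ \cite{BK1,KK,Li}. In cases (1) and (2), our surjection is therefore an isomorphism modulo every prime. Its kernel is a direct summand with finitely generated graded pieces, so it is zero. Now extend scalars to $\Bbbk$. \qed

\subsection{Proof of Theorem \ref{B}}
Work over $\Z_p$ again. Decompose the part of $T_n^\up$ belonging to a fundamental weight $f$ into shifts of objects $B_x$. Since $X^\up B_s\cong X^\up(1)\oplus X^\up(-1)$ for simple $s\in W_f$, every $x$ that occurs is the longest element of $xW_f$.

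The summands with $x\notin{}^IW$ vanish in $\NC$. For the others, $C_x(B_x)$ has rank one. So they remain indecomposable and pairwise non-isomorphic, with residue field $\F_p$. By Proposition \ref{char}, each of them has $x=x_\mu$ for some $\mu\in P_{\un h}(n)$.

Let $L_\mu$ be the graded multiplicity space of $B_{x_\mu}$, over $\F_p$. The algebra $\End_\NC(T_n^\up)$ maps onto $\prod_\mu\End_{\F_p}L_\mu$. Central elements of positive degree act by zero on each $L_\mu$, so by \eqref{ind} the subalgebra $\End_\NC(T_n)$ also maps onto this product. By Theorem \ref{A}, the non-zero $L_\mu$ are pairwise non-isomorphic simple $R_n^\kappa$-modules. Their characters are invariant under $v\mapsto v^{-1}$, because $\ch T_\bi^\up$ and the $\ch B_x$ are self-dual. This is also the normalization of the simple modules of a graded cellular algebra \cite[Proposition 2.18]{HM1}.

Taking the coefficient of $N_{x_\lambda}$ in $1\otimes\ch T_\bi^\up$ gives
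\begin{equation}\label{dec}
\sum_{\tg\in\Std(\lambda),\ \bi^\tg=\bi}v^{\deg\tg}=\sum_\mu n^p_{\lambda,\mu}\dim_ve(\bi)L_\mu .
\end{equation}
Graded characters of simple KLR modules are linearly independent \cite[Theorem 3.17]{KL1}. So a module whose character is the left side of \eqref{dec} has class $\sum_\mu n^p_{\lambda,\mu}[L_\mu]$. It remains to compare degrees and labels.

(1) Take boxes $b,b'$ in first columns, in rows $r,r'$ of components $m,m'$, with $\ct(b')=\ct(b)-de$. Then $r'-r=\kappa_{m'}-\kappa_m+de$, so $b'\prec b$ if and only if $r'>r$. The proof of Lemma \ref{dict} shows that addable boxes in second columns do not contribute to $\deg$. Thus $\deg$ is the degree used in \cite{LP}, and the left side of \eqref{dec} is the character of the cell module $\Delta^p(\lambda)$.

The blob algebra has one simple module for each $\mu\in P_{\un h}(n)$ \cite[Section 3.4]{LP}. Hence $d^p_{\lambda,\mu}=n^p_{\lambda,\tau(\mu)}$ for some permutation $\tau$. Since $d^p_{\mu,\mu}=1$, we have $x_\mu\le x_{\tau(\mu)}$, in the same orbit, for all $\mu$. So $\tau$ is the identity.

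(2) With this choice of $\kappa$, the two orders agree on all the diagonals that occur. So $\deg=\deg'$, and the left side of \eqref{dec} is the character of $S^\lambda$ \cite{BKW,HM1,Li}. The module $D^\mu$ occurs in $S^\mu$, so $D^\mu=L_{\mu'}$ for some $\mu'$ with $x_\mu\le x_{\mu'}$. It then occurs in $S^{\mu'}$, and cellularity shows that $\mu'$ dominates $\mu$.

Let $\ct(\mu)$ be the sum of the contents of the boxes of $\mu$. Then
\[
\sum_{j=1}^ha_\mu(j)^2=\sum_{j=1}^ha_\varnothing(j)^2+n-2\ct(\mu).
\]
Apply Lemma \ref{convex} with $\chi$ the square and $\eta=0$ on $\{1,\dots,h\}$. It gives $\ct(\mu')\le\ct(\mu)$.

On the other hand, $\ct$ is strictly increasing for the dominance order. This is clear when the sizes of the components are unchanged. Otherwise $\sum_m\kappa_m|\mu^{(m)}|$ grows by more than $2n^2$, while the rest of the sum changes by at most $n^2$. Therefore $\mu'=\mu$. \qed

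\begin{rem}\label{regular}
In the blob case, let $\mu$ be regular, and let $\bi^\mu$ and $\un w_\mu$ be the residue sequence and the reduced expression attached to it in \cite{LP}. Then $x_\mu=w_\mu$. By Proposition \ref{char} and \cite[Theorem 4.9]{LP}, the objects $T_{\bi^\mu}$ and $BS(\un w_\mu)$ have the same character, so they are isomorphic over $\Z_p$. For regular $\mu,\nu$ in one orbit, Theorem \ref{A}(1) over $\F_p$ therefore restricts to isomorphisms
\[
e(\bi^\nu)B_{l,n}(\kappa)e(\bi^\mu)\cong\F_p\otimes_R\Hom\big(BS(\un w_\mu),BS(\un w_\nu)\big)
\]
compatible with composition. This is, for our realization, the categorical conjecture of \cite{LP} proved in \cite{BCH}. Taking graded dimensions gives \cite[Theorem 1.3]{LP}.
\end{rem}

\end{document}
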